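# Landau Damping beyond the Stability Threshold

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Small density waves in a collisionless plasma or a self-gravitating gas die out when the equilibrium satisfies Penrose's stability condition [12]. This is Landau damping. A gas that slowly expands or is slowly compressed can leave the stable regime, and one would like to know when the instability actually appears.

For ordinary differential equations it typically appears late. The perturbation must first regain all the amplitude that it lost during the stable phase. This is the entry–exit rule. It is not clear that the rule, or any delay, should survive in a collisionless gas. The unstable eigenvalue comes out of the continuous spectrum, so there is no stable eigenvalue to follow. Moreover, Landau damping is reversible. A damped wave is stored in fine filaments of the distribution function, and the nonlinearity can bring it back as a plasma echo [8].

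We prove that the delay exists for the nonlinear Vlasov–Poisson equation, for analytic perturbations whose size is independent of the speed of passage. We find its exact length for monotone passages in one dimension, under a spectral condition, and for the Jeans instability of a Maxwellian in every dimension, after an arbitrary stable history. The entry–exit rule turns out to be false in general. Echoes can end the delay early, even for exponentially small data and even when the linearized equation is damped for all time.

Sections 2 and 3 state the problem and the results, and Section 4 derives their consequences. Sections 5–7 provide a linear estimate, a nonlinear upper bound and a lower bound for echoes. The Theorem is proved in Section 8.

### 1.1 The Vlasov–Poisson equation

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ carry normalized measure. On $\mathbb T^d\times\mathbb R^d$ we consider

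$$\partial_tf+v\cdot\nabla_xf+\kappa(\varepsilon t)\,E\cdot\nabla_vf=0,\qquad E=-\nabla\Delta^{-1}\Big(\int f\,dv-\iint f\,dv\,dx\Big).\tag{1}$$

The coupling $\kappa$ is a continuous real function of the slow time $s=\varepsilon t$, constant for large $s$. Gravity corresponds to $\kappa>0$ and a plasma to $\kappa<0$. In comoving variables, a gas on an expanding three-dimensional torus obeys an equation of this form, with $|\kappa|$ proportional to the scale factor.

The equilibrium $\mu(v)$ is a Schwartz probability density with $|\hat\mu(\xi)|\le C_be^{-b|\xi|}$ for every $b$. The main example is the Maxwellian, $\hat\mu(\xi)=e^{-|\xi|^2/2}$. Write $f=\mu+h$, let $\hat h(t,k,\xi)$ be the Fourier transform in $(x,v)$, and put

$$g(t,k,\eta)=\hat h(t,k,\eta-kt),\qquad \rho_k(t)=g(t,k,kt).$$

Then $\hat E_k=ik\rho_k/|k|^2$, and (1) becomes

$$g=\hat h_0+\mathcal Lg+\mathcal N(g,g),\tag{2}$$

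where

$$\mathcal Lg(t,k,\eta)=\int_0^t\kappa(\varepsilon\tau)\frac{k\cdot(\eta-k\tau)}{|k|^2}\,g(\tau,k,k\tau)\,\hat\mu(\eta-k\tau)\,d\tau,$$

$$\mathcal N(g,g')(t,k,\eta)=\sum_{l\ne0}\int_0^t\kappa(\varepsilon\tau)\frac{l\cdot(\eta-k\tau)}{|l|^2}\,g(\tau,l,l\tau)\,g'(\tau,k-l,\eta-l\tau)\,d\tau .$$

For $k=0$ we set $\mathcal Lg=0$. Equation (2) also makes sense for complex $h_0$.

### 1.2 The frozen equation

Dropping $\mathcal N$ and taking $\eta=kt$ gives a Volterra equation of the form

$$\rho(t)=F(t)+\int_{t_0}^t\kappa(\varepsilon\tau)K_k(t-\tau)\rho(\tau)\,d\tau,\qquad K_k(u)=u\,\hat\mu(ku).\tag{3}$$

If the coupling is frozen at time $s$, the exponential rates of (3) are the zeros of the entire function

$$D_k(s,z)=1-\kappa(s)\int_0^\infty K_k(u)e^{-zu}\,du .$$

These are the Landau poles. Only those with positive real part are unstable eigenvalues. Those in the left half plane are resonances.

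## 2 Slow passage through the threshold

### 2.1 Formulation of the problem

Fix a radius of analyticity $a>0$. Let $\mathcal A_a$ be the complex Banach space of data with continuous $\hat h_0$ and

$$\|h_0\|_a=\sup_{k,\xi}e^{a(|k|+|\xi|)}|\hat h_0(k,\xi)|<\infty .$$

We call $h_0\in\mathcal A_a$ *physical* if $\mu+h_0\ge0$ and $(1+|v|)^{d+1}h_0$ is bounded.

Choose continuous, eventually constant functions $\Lambda_n\le\Lambda_1=:\Lambda$, $n\ge1$, such that

$$D_k(s,z)\ne0\quad\text{if }|k|_\infty=n\text{ and }\operatorname{Re}z>\Lambda_n(s).$$

We assume that $\Lambda<0$ on $[0,s_c)$ and $\Lambda(s_c)=0$, for some $s_c>0$. The damping rate and the accumulated growth are

$$\gamma(s)=-\Lambda(s),\qquad G(s)=\int_0^s\max(\Lambda,0)\,ds'.$$

For the Maxwellian with $\kappa>0$, we always take for $\Lambda_n(s)$ the real root $z$ of

$$\kappa(s)\int_0^\infty ue^{-n^2u^2/2-zu}\,du=1 .$$

This is allowed because the integrand is positive and decreases in $n$ and in $z$. By scaling, $\Lambda_n=n\lambda(\kappa/n^2)$, where $\lambda:(0,\infty)\to\mathbb R$ is an increasing bijection with $\lambda(1)=0$. Thus the Jeans threshold is $\kappa=1$, and $\Lambda_n\le n\Lambda$.

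The problem is to find those $S$ for which small data stay damped up to time $S/\varepsilon$, uniformly as $\varepsilon\to0$.

### 2.2 The delay as a problem of echoes

The following picture motivates our definition. Say that a wave has *cost* $c$ if its amplitude is about $e^{-c/\varepsilon}$. Under linear propagation, the cost of a wave with wave number $n$ changes at the rate $-\Lambda_n$.

A wave with wave number $n_j$, present at time $s_j$, leaves behind a filament with velocity frequency $n_js_j/\varepsilon$. The nonlinearity multiplies filaments, which adds their frequencies and their costs. The initial data supply any fixed wave number at no cost, and a frequency $y/\varepsilon$ at cost $ay$. The product becomes a density wave with wave number $n$ at the time $s$ given by $ns=y+\sum n_js_j$.

What matters at the threshold is therefore the cheapest wave that can be produced by repeating these two operations.

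## 3 Existence and length of the delay

**Definition 3.1.** Let $I$ be an interval starting at $0$. A *cost family* on $I$ for the radius $a$ and the rates $(\nu_n)$ is a sequence of functions $c_n:I\to[0,\infty)$ such that

$$c_n(s)\le c_n(s')-\int_{s'}^s\nu_n\qquad\text{for }s'\le s,\tag{4}$$

$$c_n(s)\le ay+\sum_{j=1}^pc_{n_j}(s_j)\qquad\text{whenever }p\ge0,\ y\ge0,\ s_j\le s,\ ns\le y+\sum_{j=1}^pn_js_j .\tag{5}$$

The *reserve* $B$ is the supremum of $c_1(s_c)$ over all cost families on $[0,s_c]$ for $a$ and $(\Lambda_n)$.

The reserve can often be computed from the next lemma.

**Lemma 3.2.** *If $\Lambda_n\le n\Lambda$ on $[0,s_c]$, then*

$$\int_0^{s_c}\min\Big\{a,\min_{[0,s]}\gamma\Big\}\,ds\;\le\;B\;\le\;\int_0^{s_c}\min\{a,\gamma(0),\gamma(s)\}\,ds .$$

### 3.1 The Theorem

The stability statement below holds for every $\mu$ and $\kappa$ as above, in every dimension. We prove that it is sharp in two cases. In both we suppose that $G(s_*)=B$ for some $s_*>s_c$, and that $\Lambda>0$ on $(s_c,s_*]$.

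**(J)** $\mu$ is the Maxwellian and $\kappa>0$.

**(P)** $d=1$, and:

- On $[0,s_c]$, $\Lambda$ is nondecreasing, $\Lambda\ge-a$ and $\Lambda_n\le n\Lambda$.
- $D_1(0,\cdot)$ has a zero with real part $\Lambda(0)$.
- For some $b>0$ and all $s\le s_*$, $D_1(s,\cdot)$ has no zero with $\Lambda(s)-b\le\operatorname{Re}z<\Lambda(s)$.

**Theorem 3.3.**

**(a)** *Let $s_c<S\le\infty$ and $G(S)<B$. If $S=\infty$, let the final value of $\Lambda$ be negative. For every $\beta>0$ there are $\delta,\theta,\varepsilon_0,C>0$ with the following property. If $\varepsilon<\varepsilon_0$ and $\|h_0\|_a<\delta$, the solution exists up to time $S/\varepsilon$ and satisfies*

$$\|E(t)\|_\infty\le C\|h_0\|_a\,e^{-\theta t}.$$

*For $s_c\le\varepsilon t\le S$ it also satisfies*

$$\|E(t)\|_\infty\le C\|h_0\|_a\,e^{(G(\varepsilon t)-B+\beta)/\varepsilon}.$$

**(b)** *Assume (J) or (P). For every $S>s_*$ there are $\alpha,e_0>0$ and, for all small $\varepsilon$, physical data with*

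$$\|h_0\|_a\le e^{-\alpha/\varepsilon},\qquad \sup_{t\le S/\varepsilon}\|E(t)\|_\infty\ge e_0 .$$

In cases (J) and (P), stability is therefore lost exactly at $s_*$.

**Remark 3.4.** Case (P) includes plasmas near a nondegenerate threshold $\kappa_c$. Suppose that at $\kappa_c$ the only zero of the $D_k$, $k\ge1$, in $\operatorname{Re}z\ge0$ is a simple imaginary zero of $D_1$, and that it crosses the axis transversally. For even $\mu$, a conjugate pair is also allowed. Near $\kappa_c$ all other zeros then satisfy $\operatorname{Re}z\le-b'k$ for some $b'>0$. So the conditions in (P) hold, with $\Lambda_n=\min(\Lambda,n\Lambda)$, for monotone passages that stay close to $\kappa_c$. An example is the two-stream equilibrium $\mu\propto v^2e^{-v^2/2}$ at $\kappa_c=-1$.

Part (a) allows any number of unstable intervals. We prove sharpness only when the reserve is used up in the first one, and we do not describe the saturation of the instability.

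**Corollary 3.5.**

**(a)** *In case (P) the entry–exit rule $\int_0^{s_*}\Lambda=0$ holds. It holds in case (J) if $\kappa$ is nondecreasing on $[0,s_c]$ and $a\ge\gamma(0)$.*

**(b)** *In case (J), if $\max\{\kappa,\kappa(0)\}$ is nondecreasing on $[0,s_c]$, then*

$$\int_{s_c}^{s_*}\Lambda\,ds=\int_0^{s_c}\min\{a,\gamma(0),\gamma(s)\}\,ds .$$

*Thus damping in excess of the initial rate does not lengthen the delay.*

**(c)** *For the Maxwellian there are $\kappa>0$ and $a$ such that the linearized equation satisfies $\|E(t)\|_\infty\le C\|h_0\|_ae^{-\theta t}$ for all $t\ge0$, uniformly for small $\varepsilon$, while (1) is unstable in the sense of Theorem 3.3 (b).*

**(d)** *For the Maxwellian with $\kappa>0$, suppose that $\Lambda>0$ just after $s_c$. Then there is no delay in any non-analytic Gevrey class: for every $S>s_c$, data exponentially small in that class produce a field of order one before time $S/\varepsilon$.*

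### 3.2 Earlier contributions

Delayed loss of stability was discovered by Shishkova [14]. Neishtadt proved it for analytic finite-dimensional systems [10]; see [11] for recent work. Su [15] and Kaper and Vo [7] study it for reaction–diffusion equations, where the damping is dissipative.

Mouhot and Villani [9] proved nonlinear Landau damping for constant coupling under the Penrose condition. Shorter proofs and extensions are in [2, 4]. The closest result with time-dependent coupling is that of Fajman and Urban [3], who prove damping on an expanding torus in a regime where no threshold is crossed. To our knowledge it has been open whether nonlinear damping persists after a crossing, and for how long.

Several of our tools have precedents. The variables in (2), the decreasing radius of analyticity and the separate norm for the density come from [9, 2, 4]. Bedrossian [1] proved lower bounds for long chains of gravitational echoes. The passage from linear growth to order one follows the pattern of Guo and Strauss [6]. Freezing the dynamics at the time of observation is a classical device, which Pickl [13] uses for a Dirac bound state entering the continuum. The new ingredients are the weights built from cost families and the matching lower bound of Section 7.

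**Notation.** Constants $C$ may change from line to line and never depend on $\varepsilon$. We write $\langle u\rangle=1+|u|$ and $\langle k,\eta\rangle=1+|k|+|\eta|$. Throughout, $\varepsilon$ is sufficiently small.

## 4 The reserve and the entry–exit rule

**Proof of Lemma 3.2.** By (5), every cost family satisfies $c_1(u)\le au$ and $c_1(s+u)\le c_1(s)+c_1(u)$. With (4) this gives

$$c_1(s+u)-c_1(s)\le\min\Big\{au,\ \int_0^u\gamma,\ \int_s^{s+u}\gamma\Big\}.$$

Summing over finer and finer partitions of $[0,s_c]$ proves the upper bound.

For the lower bound, let $\underline\gamma(s)=\min\{a,\min_{[0,s]}\gamma\}$ on $[0,s_c]$, and $\underline\gamma=0$ afterwards. The function $\Gamma(y)=\int_0^y\underline\gamma$ is concave, nondecreasing and at most $ay$. In particular it is subadditive, so $c_n(s)=\Gamma(ns)$ satisfies (5). It satisfies (4) because $n\underline\gamma(ns)\le n\gamma(s)\le-\Lambda_n(s)$. $\square$

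**Proof of Corollary 3.5.** In (a) and (b) the two bounds of Lemma 3.2 coincide.

For (d), note that $0<B\le as_c$. Hence $s_*\to s_c$ as $a\to0$. Every norm $\|\cdot\|_a$ controls every non-analytic Gevrey norm, so Theorem 3.3 (b) with small $a$ gives the claim.

For (c) we may prescribe $\Lambda$, since $\lambda$ is a bijection. Let $\Lambda$ be positive on $(1,2)$ and negative outside $[1,2]$, with

$$\Lambda(0)=-1,\qquad\int_0^1\Lambda=-3,\qquad\int_1^2\Lambda=2 .$$

Take $a>\max\gamma$. Then $B\le1<G(2)$, so Theorem 3.3 (b) applies.

On the other hand, $\int_0^s\Lambda\le-2\theta s$ for all $s$ and some $\theta\in(0,a)$. The linearized density solves (3) with $|F(t)|\le\|h_0\|_ae^{-a|k|\langle t\rangle}$. For large $|k|$ we have $\|\kappa\|_\infty\int|K_k|e^{au}du\le\frac12$, and so $|\rho_k(t)|\le2\|h_0\|_ae^{-a|k|-at}$. For the remaining $k$, Lemma 5.1 below with $\nu=\Lambda+\theta$ gives

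$$|\rho_k(t)|\le C\|h_0\|_a\exp\int_0^t\nu(\varepsilon\tau)\,d\tau\le C\|h_0\|_ae^{-\theta t}.\qquad\square$$

## 5 Freezing the coupling

The next lemma makes no distinction between eigenvalues and resonances, so it can be used across the threshold.

**Lemma 5.1.** *Fix $k\ne0$. Let $I$ be a compact interval or $[0,\infty)$. Let $\nu$ be continuous on $I$, and eventually constant in the second case. Suppose that $D_k(s,z)\ne0$ for $s\in I$ and $\operatorname{Re}z=\nu(s)$. Then there are $C,L$ with the following property.*

*Let $\rho$ be a continuous solution of (3) on $[t_0,t_1]\subset I/\varepsilon$, and put $\omega(t)=\exp(-\int_{t_0}^t\nu(\varepsilon\tau)d\tau)$. Then either*

$$\max\omega|\rho|\le C\max\omega|F|,\tag{6}$$

*or the maximum of $\omega|\rho|$ is attained in $[t_1-L,t_1]$. If $D_k(s,z)\ne0$ also for $\operatorname{Re}z>\nu(s)$, then (6) always holds.*

**Proof.** We use the following form of the theorems of Wiener and Paley–Wiener [5, Ch. 2, §4]. If $Q\in L^1(\mathbb R)$ and $1-\hat Q$ has no real zero, then $\delta_0-Q$ has a convolution inverse $\delta_0+R$ with $R\in L^1(\mathbb R)$. If $Q$ is supported in $[0,\infty)$ and its Laplace transform omits the value $1$ in $\operatorname{Re}z\ge0$, then $R$ is supported in $[0,\infty)$.

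Apply this to $Q_s(u)=\kappa(s)K_k(u)e^{-\nu(s)u}1_{u>0}$. These kernels form a compact subset of $L^1$. Inversion is continuous, so the same is true of the $R_s$.

Let $\psi=\omega\rho$, extended by zero, and let $M=\max|\psi|$ be attained at $t$. Put $s=\varepsilon t$ and $\phi=\psi-Q_s*\psi$. Then $|\phi|\le CM$ everywhere, and $\phi=0$ to the left of $t_0$.

For $t'\in[t_0,t_1]$, equation (3) shows that $\phi(t')-\omega(t')F(t')$ equals

$$\int_0^{t'-t_0}K_k(u)\Big[\kappa(\varepsilon(t'-u))\,e^{-\int_{t'-u}^{t'}\nu(\varepsilon\tau)d\tau}-\kappa(s)e^{-\nu(s)u}\Big]\psi(t'-u)\,du .$$

For fixed $L$ and $|t'-t|\le L$ this is $o(1)M$ as $\varepsilon\to0$, by uniform continuity of $\kappa,\nu$ and the decay of $K_k$.

If $t\le t_1-L$, the identity $\psi=\phi+R_s*\phi$ therefore gives

$$M\le C\max\omega|F|+o(1)M+CM\int_{|u|>L}|R_s| .$$

Choosing first $L$ large and then $\varepsilon$ small proves (6). If $R_s$ is supported in $[0,\infty)$, only times $t'\le t$ enter, and the restriction on $t$ is not needed. $\square$

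## 6 Solutions with prescribed cost

**Lemma 6.1.** *Let $I=[0,S]$ or $[0,\infty)$, $0<a'<a$ and $\vartheta>0$. Let $(c_n)$ be a cost family on $I$ for $a'$ and $(\Lambda_n+\vartheta)$. Then there are $\delta,\theta,C>0$ such that (2) has a solution on $I/\varepsilon$ whenever $\|h_0\|_a<\delta$, and*

$$|g(t,k,kt')|\le C\|h_0\|_a\,e^{-\theta|k|\langle t'\rangle-c_1(\varepsilon t)/\varepsilon}\qquad(k\ne0,\ t'\ge t).\tag{7}$$

*The solution is the limit of the iteration $g\mapsto(1-\mathcal L)^{-1}(\hat h_0+\mathcal N(g,g))$, started at $0$. Each $\rho_k(t)$ is holomorphic in $h_0$, with Lipschitz constant at most $C$.*

**Proof.** For $y\ge0$ define

$$\sigma(s,y)=\inf\Big\{a'y_0+\sum_jc_{n_j}(s_j):\ y_0\ge0,\ s_j\le s,\ y\le y_0+\sum_jn_js_j\Big\}.$$

This function is nonincreasing in $s$. It is nondecreasing and subadditive in $y$, and $0\le\sigma\le a'y$. By (5), $\sigma(s,ns)=c_n(s)$.

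Let $0<3\theta\le a-a'$, with $\theta$ to be fixed below. Put $r(t)=\theta(1+\langle t\rangle^{-1/2})$ and

$$A(t,k,\eta)=\exp\Big(r(t)(|k|+|\eta|)+\varepsilon^{-1}\sigma(\varepsilon t,\varepsilon|\eta|_\infty)\Big).$$

For $\tau\le t$ and all $l,\zeta$, the properties of $\sigma$ give

$$A(t,k,\eta)\le\Theta\,A(\tau,l,\zeta)\,A(\tau,k-l,\eta-\zeta),\qquad\Theta=e^{-(r(\tau)-r(t))(|k|+|\eta|)}.\tag{8}$$

Let $m=d+4$ and $W_k(t)=\langle k,kt\rangle^{m+1}A(t,k,kt)$. We work with continuous $g$ and the norm $\|g\|=\|g\|_{(1)}+\|g\|_{(2)}$, where

$$\|g\|_{(1)}=\sup_{t,k,\eta}\langle k,\eta\rangle^mA|g|,\qquad\|g\|_{(2)}=\sup_{t,\,k\ne0}W_k(t)|g(t,k,kt)| .$$

Since $A\le e^{(a-\theta)(|k|+|\eta|)}$, we have $\|\hat h_0\|\le C\|h_0\|_a$. We need two estimates, which are proved below.

**Lemma 6.2.** *For small $\theta$, $\|(1-\mathcal L)^{-1}F\|\le C\|F\|$.*

**Lemma 6.3.** *$\|\mathcal N(g,g')\|\le C\|g\|\,\|g'\|$.*

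By these lemmas the iteration is a contraction on a small ball whose radius is independent of $\varepsilon$. This gives $\|g\|\le C\|h_0\|_a$ and the Lipschitz bound. The iterates are polynomials in $h_0$ and converge uniformly, so the limit is holomorphic. Finally, (7) holds because $\sigma(s,y)\ge\sigma(s,s)=c_1(s)$ for $y\ge s$. $\square$

For physical data the function $h$ so obtained is real and smooth, and $\mu+h$ is transported by the field defined through the $\rho_k$. Along characteristics, $\langle v\rangle^{d+1}h$ stays bounded on bounded time intervals. So the $\rho_k$ are the true Fourier coefficients of the density, and we have the classical solution of (1).

**Proof of Lemma 6.2.** The equation $g=F+\mathcal Lg$ is solved by first solving (3), with source $F(t,k,kt)$, for each $k\neq0$. Write $u=t-\tau$. By (8),

$$W_k(t)\le W_k(\tau)\langle ku\rangle^{m+1}e^{a|k|u}.$$

Moreover,

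$$\|\kappa\|_\infty\int_0^\infty|K_k(u)|\langle ku\rangle^{m+1}e^{a|k|u}\,du\le C|k|^{-2}.$$

This is at most $\frac12$ for $|k|>k_0$, where $k_0$ does not depend on $\theta$. For these $k$ we get $W_k|\rho_k|\le2\|F\|$.

Now require $3\theta k_0\le\vartheta/2$. Let $|k|\le k_0$ and $n=|k|_\infty$. By (4),

$$\frac{W_k(t)}{W_k(\tau)}\le\langle ku\rangle^{m+1}e^{2\theta|k|u}\,e^{-\int_\tau^t(\Lambda_n(\varepsilon\tau')+\vartheta)d\tau'}\le Ce^{-\int_\tau^t(\Lambda_n(\varepsilon\tau')+\vartheta/2)d\tau'}.$$

Lemma 5.1 on $[0,t]$, with $\nu=\Lambda_n+\vartheta/2$, gives $W_k(t)|\rho_k(t)|\le C\|F\|$. Hence $\|g\|_{(2)}\le C\|F\|$.

For the other norm put $\xi=\eta-k\tau$. By (8),

$$\langle k,\eta\rangle^mA(t,k,\eta)\le W_k(\tau)\langle\xi\rangle^me^{a|\xi|}.$$

Since $\int\langle\xi\rangle^{m+1}e^{a|\xi|}|\hat\mu(\xi)|\,d\tau\le C$, it follows that $\|\mathcal Lg\|_{(1)}\le C\|g\|_{(2)}$. $\square$

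**Proof of Lemma 6.3.** Put

$$X=\langle l,l\tau\rangle,\qquad Y=\langle k-l,\eta-l\tau\rangle,\qquad Z=\langle k,\eta\rangle .$$

Then $Z\le2\max(X,Y)$ and $X\ge|l|\langle\tau\rangle$. We estimate $g$ by $\|g\|_{(2)}$ and $g'$ by $\|g'\|_{(1)}$. By (8), it suffices to bound

$$\sum_{l\ne0}\int_0^t|\eta-k\tau|\,\frac{Z^{m'}}{X^{m+1}Y^m}\,\Theta\,d\tau$$

uniformly in two situations: for $m'=m$ and all $\eta$, and for $m'=m+1$ and $\eta=kt$.

*Case 1: $m'=m$, $X\le Y$.* Use $|\eta-k\tau|\le(|k|+|\eta|)\langle\tau\rangle$ and $\langle\tau\rangle^{-m}\le C|r'(\tau)|$. The integrand is at most

$$C|l|^{-m-1}|r'(\tau)|(|k|+|\eta|)\,\Theta=C|l|^{-m-1}\partial_\tau\Theta .$$

The sum of the integrals is bounded because $\Theta\le1$.

*Case 2: $m'=m$, $Y\le X$.* Here $|\eta-k\tau|\le|\eta-l\tau|+|k-l|\tau\le YX$. The integrand is at most $CY^{1-m}$. Its integral is at most $C\langle k-l\rangle^{2-m}$, which is summable.

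In the remaining cases $\eta=kt$. With $u=t-\tau$ we have $|\eta-k\tau|=|k|u$ and $r(\tau)-r(t)\ge\theta u/(2\langle t\rangle\langle\tau\rangle^{1/2})$. Therefore

$$\Theta\le\exp\Big(-\frac{\theta|k|u}{2\langle\tau\rangle^{1/2}}\Big)\le C\langle\tau\rangle^3\langle ku\rangle^{-6}.\tag{9}$$

*Case 3: $m'=m+1$, $X\le Y$.* Since $Z\le2|k|\langle\tau\rangle\langle ku\rangle$, the integrand is at most

$$C|l|^{-m-1}|k|\langle ku\rangle^2\langle\tau\rangle^{-m}\Theta\le C|l|^{-m-1}|k|\langle ku\rangle^{-4}.$$

This is integrable in $u$ and summable in $l$, uniformly in $k$.

*Case 4: $m'=m+1$, $Y\le X$.* The integrand is at most $C\langle ku\rangle Y^{-m}\Theta$. If $l=k$, then $Y=\langle ku\rangle$ and the integral is bounded.

If $l\ne k$, the identity $kt-l\tau=ku+(k-l)\tau$ gives $\langle\tau\rangle\le Y\langle ku\rangle$. By (9) the integrand is then at most $C\langle ku\rangle^{-2}\langle k-l\rangle^{3-m}$. This suffices because $m-3>d$. $\square$

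## 7 Positive solutions

In this section we assume (J) and $d=1$. Fix $S\in(s_c,s_*)$. Section 8.1, which does not use the present section, shows that Lemma 6.1 applies on $[0,S]$. We shall find complex solutions in which echoes cannot cancel.

Let $\chi$ be continuous, with $0\le\chi\le1$, $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. A *seed* is a family of data, indexed by $\varepsilon$, whose Fourier transform is a finite sum of terms

$$e^{-w/\varepsilon}\,\delta_{k,\ell}\,\chi(\xi)\,e^{-(\xi-y/\varepsilon)^2/2}.\tag{10}$$

Here $\ell\in\mathbb Z$, $y>0$ and $w>ay$ are independent of $\varepsilon$. Seeds are exponentially small in $\mathcal A_a$.

**Lemma 7.1.** *For every $s\in(s_c,S)$ and $\beta>0$ there is a seed with*

$$\rho_1(s/\varepsilon)\ge e^{(G(s)-B-\beta)/\varepsilon}.$$

**Proof.**

*Step 1: An invariant cone.* Write $\xi=\eta-kt$. Let $\mathcal P$ be the cone of functions $g$ such that

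$$g\ge0\ \text{ if }\xi\ge0,\qquad\qquad g=0\ \text{ if }k\le0\text{ and }\xi\le0 .$$

For $g\in\mathcal P$ we have $\rho_l\ge0$ for $l>0$ and $\rho_l=0$ for $l<0$. For a seed, $\hat h_0\in\mathcal P$.

Let $g,g'\in\mathcal P$. In $\mathcal N(g,g')$ only $l>0$ contributes. The factor $g'(\tau,k-l,\eta-l\tau)$ is evaluated at the value $\xi(\tau)=\eta-k\tau$ of $\xi$. So the integrand is nonnegative when $\xi(\tau)\ge0$, and it vanishes when $k\le0$ and $\xi(\tau)\le0$. The same holds for the integrand of $\mathcal Lg$.

If $k>0$, then $\xi(t)\ge0$ implies $\xi(\tau)\ge0$ for all $\tau\le t$. If $k\le0$, the integrands are always nonnegative, and $\xi(t)\le0$ implies $\xi(\tau)\le0$. Hence $\mathcal L$ and $\mathcal N$ preserve $\mathcal P$. So does $(1-\mathcal L)^{-1}$, by its Volterra series.

Applying this to the iteration of Lemma 6.1 and to differences of iterates, we obtain three facts:

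- The solution with a seed as its datum lies in $\mathcal P$.
- At a point with $\xi\ge0$, every term and every integrand in (2) is nonnegative.
- Adding a second seed can only increase $\rho_n$, for every $n\ge1$.

For $0<s<S$, let $q_n(s)$ be the infimum of those $c$ for which some seed gives $\rho_n\ge e^{-c/\varepsilon}$ on $[s/\varepsilon,s/\varepsilon+1]$, for all small $\varepsilon$. By (7), $q_n\ge0$.

*Step 2: Linear propagation.* Suppose that $\rho_n\ge e^{-c/\varepsilon}$ on $[t',t'+1]$, and let $\beta'>0$. We claim that

$$\rho_n(t)>C^{-1}\exp\Big(-\frac c\varepsilon+\int_{t'}^t(\Lambda_n(\varepsilon\tau)-\beta')\,d\tau\Big)\qquad(t'\le t\le S/\varepsilon).\tag{11}$$

By Step 1,

$$\rho_n(t)\ge\int_{t'}^t\kappa(\varepsilon\tau)K_n(t-\tau)\rho_n(\tau)\,d\tau .\tag{12}$$

By the definition of $\Lambda_n$ we can choose $L\ge1$ such that

$$\min_{0\le s\le S}\ \kappa(s)\int_0^LK_n(u)e^{-(\Lambda_n(s)-\beta')u}\,du>1 .$$

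Since $K_n>0$ on $(0,\infty)$, (12) gives (11) on $[t',t'+L]$ for a suitable $C$. Suppose that equality in (11) first occurs at a later time $t$. Insert (11) for $t-L\le\tau<t$ into (12). By the choice of $L$ and uniform continuity, this gives strict inequality at $t$, a contradiction.

In particular,

$$q_n(s)\le q_n(s')-\int_{s'}^s\Lambda_n\qquad(0<s'\le s<S).\tag{13}$$

*Step 3: Echoes.* Let $p\ge0$, $y>0$, $0<s_1\le\dots\le s_p<s<S$ and $ns=y+\sum n_js_j$. We claim that

$$q_n(s)\le ay+\sum_jq_{n_j}(s_j).\tag{14}$$

Take the sum of seeds that nearly realize the $q_{n_j}(s_j)$. Add one term (10) with this $y$, with $\ell=n-\sum n_j$ and with $w$ close to $ay$. Let

$$t\in s/\varepsilon+[0,1],\qquad t_j\in I_j:=s_j/\varepsilon+[j-1,j].$$

By (11), the lower bound for $\rho_{n_j}$ holds on $I_j$ up to a constant factor.

The function

$$\xi(\tau)=n(t-\tau)-\sum_jn_j\max(t_j-\tau,0)$$

is concave, with $\xi(0)=y/\varepsilon+O(1)$ and $\xi(t)=0$. So it is nonnegative on $[0,t]$, and $\xi(t_j)\ge\xi(0)(1-t_j/t)\ge1$.

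We may therefore insert (2) into itself $p$ times, keeping only $l=n_j$ and $\tau\in I_j$, for $j=p,\dots,1$. By Step 1, everything discarded is nonnegative. This gives

$$\rho_n(t)\ge\int_{I_1\times\dots\times I_p}\hat h_0(\ell,\xi(0))\prod_{j=1}^p\kappa(\varepsilon t_j)\frac{\xi(t_j)}{n_j}\rho_{n_j}(t_j)\,dt_j .$$

Since $\hat h_0(\ell,\xi(0))\ge C^{-1}e^{-w/\varepsilon}$, (14) follows. The case $p=0$ gives $q_n(s)\le ans$.

*Step 4: Comparison with the reserve.* On $[0,s_c]$ put $c_n(s)=\sup_{0<s'\le s}q_n(s')$ and $c_n(0)=0$. Condition (4) follows from (13), from $\Lambda_n\le0$, and from $c_n(s)\le ans$.

To check (5), let $ns\le y+\sum n_js_j$ with $0<s_j\le s$. Terms with $s_j=0$ can be omitted. For $0<s''<s'\le s$ and $\beta'>0$, put

$$\varrho=\frac{ns''}{y+\beta'+\sum n_js_j}<\frac{s''}s .$$

Then (14) applies at time $s''$, with $\varrho(y+\beta')$ in place of $y$ and with the times $\varrho s_j<s''$. It gives

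$$q_n(s'')\le a(y+\beta')+\sum_jc_{n_j}(s_j).$$

Use (13), let $s''\uparrow s'$ and $\beta'\downarrow0$, and take the supremum over $s'$. This proves (5).

So $(c_n)$ is a cost family, and $q_1(s_c)\le c_1(s_c)\le B$. One more application of (13) proves the Lemma. $\square$

## 8 Proof of Theorem 3.3

### 8.1 Control of the field while $G<B$

We may assume that $\beta<B-G(S)$. Choose a cost family $(c_n)$ on $[0,s_c]$ with $c_1(s_c)>B-\beta/2$. For $s_0<s_c$ and $0<\vartheta_0<1$ define

$$\tilde c_n(s)=\begin{cases}(1-\vartheta_0)\min\{c_n(s),c_1(s_0)\},&s\le s_0,\\[2pt](1-\vartheta_0)c_1(s_0)-\int_{s_0}^s\max(\Lambda+\vartheta_0,0),&s\ge s_0.\end{cases}$$

The two formulas agree at $s_0$, because (5) gives $c_1(s_0)\le c_n(s_0)$. By (4), $c_1(s_0)\ge c_1(s_c)-\int_{s_0}^{s_c}\gamma$. So for $s_0$ close to $s_c$ and small $\vartheta_0$,

$$\tilde c_n(s)\ge B-G(s)-\beta>0\qquad(s_0\le s\le S).\tag{15}$$

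For $S=\infty$ this uses that the final value of $\Lambda$ is negative.

Put $\vartheta=\vartheta_0\min\{1,\min_{[0,s_0]}\gamma\}>0$. We check that $(\tilde c_n)$ is a cost family for $(1-\vartheta_0)a$ and $(\Lambda_n+\vartheta)$.

Condition (4) holds before $s_0$ because $(1-\vartheta_0)|\Lambda_n|\le|\Lambda_n|-\vartheta$. It holds after $s_0$ because $\Lambda_n+\vartheta\le\Lambda+\vartheta_0$.

For $s\le s_0$, condition (5) survives taking the minimum with a constant. For $s>s_0$, recall that $\tilde c_n$ is nonincreasing after $s_0$ and independent of $n$ there. If some $s_j\ge s_0$, then already $\tilde c_{n_j}(s_j)\ge\tilde c_n(s)$. Otherwise (5), applied with $n=1$ at time $s_0$, bounds the right side below by $\tilde c_1(s_0)\ge\tilde c_n(s)$.

Lemma 6.1 now applies. Part (a) follows from (7) with $t'=t$ and from (15). $\square$

### 8.2 Physical data with maximal growth

For the Maxwellian, a one-dimensional solution multiplied by the Maxwellian in the other velocities solves (1) in dimension $d$. The norms of the data are comparable, and $B$ is the same. So from now on $d=1$. Put $\Phi=G-B$.

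**Lemma 8.1.** *Assume (J) or (P). Let $s_c<s_2<s_*$ and $\beta>0$. There are $\alpha>0$, real data with $\|h_0\|_a\le e^{-\alpha/\varepsilon}$ and $|h_0|\le e^{-\alpha/\varepsilon}\mu$, and times $t'\in[s_2/\varepsilon-C,s_2/\varepsilon]$, such that*

$$|\rho_1(t')|\ge e^{(\Phi(s_2)-\beta)/\varepsilon}.$$

**Proof.** Lemma 6.1 is available on $[0,S]$ for any $S\in(s_2,s_*)$. We first find complex data $h^+$.

*Case (J).* Take the seed of Lemma 7.1, with $\beta/2$ in place of $\beta$, and let $t'=s_2/\varepsilon$. Removing $\chi$ from (10) changes the data by $O(e^{-1/(C\varepsilon^2)})$ in $\mathcal A_a$. By the Lipschitz bound, the effect on $\rho_1$ is negligible. The resulting $h^+$ is a finite sum of terms $e^{-w/\varepsilon}\mu(v)e^{i\ell x+iyv/\varepsilon}$.

*Case (P).* Let $z_0$ be a zero of $D_1(0,\cdot)$ with real part $\Lambda(0)$. The integral $\int_{-\xi_0}^\infty\hat\mu(u)e^{-z_0u}du$ is not constant in $\xi_0$, so we can choose $\xi_0\in\mathbb R$ for which it is nonzero.

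Let $\rho$ solve (3) with $k=1$, $t_0=0$ and $F(t)=\hat\mu(t-\xi_0)$. This is the linearized density for the datum $\mu e^{ix+i\xi_0v}$. Put $\nu=\Lambda-\beta'$, with $0<\beta'<b$.

As $\varepsilon\to0$, $\rho$ converges locally uniformly to the solution $\bar\rho$ with constant coupling $\kappa(0)$. The function $e^{-\nu(0)t}\bar\rho$ is unbounded. Indeed, otherwise the Laplace transform of the equation at $z_0$ would give $\int_0^\infty Fe^{-z_0t}dt=0$.

So (6) fails on $[0,s_2/\varepsilon]$ for small $\varepsilon$. By Lemma 5.1 there is $t'\in[s_2/\varepsilon-L,s_2/\varepsilon]$ with $\omega(t')|\rho(t')|\ge1$. By Lemma 3.2, $\int_0^{s_2}\Lambda=\Phi(s_2)$. We take $h^+=e^{-\beta'/\varepsilon}\mu e^{ix+i\xi_0v}$ with $\beta'$ small.

*Passage to real data.* In both cases write $h^+=h'+ih''$ with $h',h''$ real. For some $\alpha>0$, both have norm at most $e^{-\alpha/\varepsilon}$ and modulus at most $e^{-\alpha/\varepsilon}\mu$.

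Let $\Psi(\zeta_1,\zeta_2)$ be the value of $\rho_1(t')$ for the datum $\zeta_1h'+\zeta_2h''$. By Lemma 6.1, $\Psi$ is holomorphic and bounded by $C$ on a bidisc of radius $\frac\delta3e^{\alpha/\varepsilon}$. On the closed unit bidisc it therefore differs from its Taylor polynomial $P$ of degree $N$ by $O(e^{-N\alpha/\varepsilon})$. Fix $N$ with $N\alpha>B+\beta$.

Consider $P(1,i)$ in case (J), and the value of the linear part of $P$ at $(1,i)$ in case (P). By the above, this number has modulus at least $C^{-1}e^{(\Phi(s_2)-\beta/2)/\varepsilon}$. All norms on polynomials of degree at most $N$ are equivalent. So the same lower bound, with another $C$, holds for $|P|$ at some point of $[-\frac12,\frac12]^2$. It then holds for $|\Psi|$ at that point, which gives the required real data. $\square$

### 8.3 Control of the field near and beyond $s_*$

The functions $D_k(s_*,\cdot)$ together have finitely many zeros in $\operatorname{Re}z\ge0$. So we can choose $\nu>0$ and $s_c<s_1<s_*<s_3\le S$ such that, for $s\in[s_1,s_3]$, we have $\nu<\Lambda(s)$ and no $D_k(s,\cdot)$ vanishes on $\operatorname{Re}z=\nu$.

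Next choose $s_2\in(s_1,s_*)$ close to $s_*$, and then $\beta$ small, so that

$$\Phi(s_2)-\Phi(s_1)-\nu(s_2-s_1)>2\beta,\qquad\Phi(s_2)+\nu(s_3-s_2)>\beta .\tag{16}$$

Put $t_j=s_j/\varepsilon$ and take the data of Lemma 8.1. They are physical. In one dimension the field is bounded by the mass, so the classical solution is global.

Let $b_0\in(0,1)$ be a small constant, and let $T$ be the largest time in $[0,t_3]$ with $\int_0^T\|E\|_\infty dt\le b_0$. By part (a), $\int_0^{t_2}\|E\|_\infty dt\to0$. Hence $T\ge t_2$.

Along characteristics $dh/dt=-\kappa E\mu'$, and up to time $T$ velocities change by at most $C$. Therefore

$$\|\langle v\rangle^2h(t)\|_\infty\le Cb_0\qquad(t\le T).\tag{17}$$

Put $\omega(t)=e^{-\nu(t-t_1)}$ and $M=\max_{[t_1,T]}\omega\|E\|_\infty$. Duhamel's formula from time $t_1$ gives $E=E^0+E^1+E^2$, with the following three parts.

*The free part.* Its Fourier coefficients are $\hat E^0_k(t)=ig(t_1,k,kt)/k$. By (7) and (15),

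$$\|E^0(t)\|_\infty\le Ce^{(\Phi(s_1)+\beta)/\varepsilon}.$$

*The linear part.* Here $\hat E^1_k(t)=\int_{t_1}^t\kappa(\varepsilon\tau)K_k(t-\tau)\hat E_k(\tau)d\tau$, and so

$$\max\omega|\hat E^1_k|\le Ck^{-2}\max\omega|\hat E_k| .$$

*The nonlinear part.* After an integration by parts in $v$, $E^2$ is the mean-free part of

$$\int_{t_1}^t\kappa(\varepsilon\tau)(t-\tau)\int(Eh)(\tau,x-(t-\tau)v,v)\,dv\,d\tau .$$

By (17), $\omega\|E^2\|_\infty\le Cb_0M$.

The modes of $E^1$ with large $|k|$ contribute at most $M/2$ to $M$. Each of the finitely many other $\hat E_k$ solves (3) with source $\hat E^0_k+\hat E^2_k$, so Lemma 5.1 applies to it. With $M'=\max_{[T-L,T]}\omega\|E\|_\infty$ we obtain

$$M\le C\big(e^{(\Phi(s_1)+\beta)/\varepsilon}+b_0M+M'\big),$$

where $C$ does not depend on $b_0$.

Fix $b_0$ so small that the second term can be absorbed. By Lemma 8.1,

$$M\ge e^{(\Phi(s_2)-\beta-\nu(s_2-s_1))/\varepsilon},$$

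so by (16) the first term can be absorbed too. Thus $M\le CM'$. Writing $E_*=\max_{[0,t_3]}\|E\|_\infty$, we conclude that

$$\|E(t)\|_\infty\le CE_*\,e^{-\nu(T-t)}\qquad(t_1\le t\le T).\tag{18}$$

If $T=t_3$, evaluate (18) at the time $t'$ of Lemma 8.1. The second inequality in (16) gives $E_*\ge C^{-1}$.

If $T<t_3$, then $\int_{t_1}^T\|E\|_\infty dt\ge b_0/2$. Integrating (18) gives $E_*\ge b_0/C$.

In both cases $E_*$ is bounded below independently of $\varepsilon$. This proves part (b). $\square$
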